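\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\renewcommand{\k}{\mathbf{k}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
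\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title{Universality of generic curve singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A reduced curve singularity in $\A^n$, $n\geq4$, is defined over a number field
if and only if one can add branches to it, in the same space, in such a way that
every deformation of the enlarged curve contains the original one as a constant
subfamily.

Every curve singularity over a number field is therefore a union of branches of a
generic singularity, and every numerical semigroup belongs to a branch of a
generic singularity. Stevens' conjecture that generic curve singularities have
only smooth branches fails already in embedding dimension four. The same
construction shows that the versal base spaces of unions of lines in $\A^4$ satisfy
Murphy's law in characteristic zero. The dimension four is optimal in all these
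statements.
\end{abstract}

\maketitle

\section*{Introduction}
A reduced curve singularity in three-space can be smoothed, and its versal base
space is smooth \cite{Sc}. In higher embedding dimension there are
non-smoothable curves, by work of Mumford \cite{Mu}, Pinkham \cite{Pi}, Buchweitz
\cite{Bu} and Greuel \cite{Gr}; see \cite{Bo} for recent additions. Some
singularities thus survive in the generic fibre over a component of a base space.
Stevens \cite{St} calls them \textit{generic} and asks which ones occur. In the
examples he analyses, singular branches can be broken up into smooth ones, and he
conjectures that a generic curve singularity never has a singular branch
\cite[Conj.~5.1]{St}.

We show that, on the contrary, every type of branch occurs. Say that a reduced
curve singularity $X$ \textit{freezes} a union $C$ of its branches if every
deformation of $X$ contains the trivial deformation of $C$. Our main result,
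Theorem \ref{thm:main}, is the following.
\begin{quote}\itshape
A reduced curve singularity $C\subset(\A^n,0)$, $n\geq4$, is frozen by some reduced
curve singularity $X\subset(\A^n,0)$ if and only if $C$ is defined over $\Qb$.
\end{quote}
So every such $C$, with its exact analytic type, is part of a generic singularity
(Corollary \ref{cor:generic}). For instance, there is a curve in $\A^4$ with an
ordinary cusp as a branch, from which no deformation removes the cusp.

The construction also gives control over base spaces. We prove that every
singularity defined over $\Q$ is, up to smooth factors, the versal base of a union
of lines through the origin in $\A^4$ (Theorem \ref{thm:murphy}). Vakil \cite{Va}
proved Murphy's law for isolated threefold singularities, and Jelisiejew \cite{Je}
proved it up to retraction for finite schemes in $\A^{16}$. For curves, Erman
\cite{Er} obtained it for the $\mathbb G_m$-equivariant deformations, without a
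bound on the embedding dimension.

The main theorem is of Belyi type. Its closest predecessor is the result of
Paranjape \cite{Pa} that a projective plane curve over $\Qb$ is contained in a plane
curve which is rigid under equisingular deformations. There, as in Mn\"ev's
universality theorem \cite{La,Va}, the incidences to be preserved are part of the
data. Here flatness alone has to enforce them.

The proof has three steps. We first show that suitably many general lines have no
deformations of negative weight, and that this can be seen using only equations
which vanish on a given projective curve. We use specialisation to a hyperplane,
as in Hirschowitz' m\'ethode d'Horace \cite{Hi}; the induction needs no starting
case. Next we add complete intersection curves of large degree. Each of them forces
a prescribed hypersurface to follow every deformation, up to a prescribed order.
Finally we carry out von Staudt's constructions of sum and product with these
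hypersurfaces, and so impose the equations of $C$. No computer calculations are
involved. The curves we obtain have very many branches, and we give no bound on
their number.

\section{Preliminaries}

\subsection{}\label{ssc:blowup}
We work over an algebraically closed field $\k$ of characteristic $0$, and put
$n=m+1\geq4$. Let $S=\k[x_0,\dots,x_m]$, with completion $P$ and maximal ideal
$\m\subset P$. The initial form of $f\in P$ is $f^*$. A curve singularity $X$ is
always reduced, with ideal $I_X\subset P$ and local ring $\mO_X=P/I_X$. It is
\textit{defined over} $\Qb$ if in suitable coordinates its branches are parametrised
by polynomials with algebraic coefficients. (Allowing power series gives the same
notion, as terms far beyond the conductor do not affect the ring.)

Let $\Gamma_X\subset\P^m$ be the projectivised tangent cone, a finite scheme, and
let $t$ be a general linear form. The ring of the blow-up is
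$B_X=\mO_X[x_0/t,\dots,x_m/t]$. It is finite and free over $\k[[t]]$. It is a product
of local rings indexed by the points $p$ of $\Gamma_X$, and the factor at $p$ depends
only on the branches with tangent direction $p$. We have
$t^jB_X/t^{j+1}B_X=H^0(\mO_{\Gamma_X}(j))$ for all $j$, and $\m^j\mO_X=t^jB_X$ for
large $j$.

A form of large degree vanishing on $\Gamma_X$ is the initial form of an element of
$I_X$. We call $X$ \textit{saturated} if this holds in all degrees, that is, if the
tangent cone is Cohen--Macaulay. In that case $\mO_X\cap t^jB_X=\m^j\mO_X$ for
all $j$.

\subsection{}
The letter $A$ denotes an Artinian local $\k$-algebra with residue field $\k$ and
maximal ideal $\m_A$. A deformation of $X$ over $A$ is given by an ideal
$I_A\subset P_A=P\otimes A$ lifting $I_X$, with flat quotient $\mO_A$. Inductions run
over small extensions $A\to A'=A/(\ve)$, with $\ve\m_A=0$.

\begin{lemma}\label{lem:flat}
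Let $M\to M'$ be a map of $A$-modules which is injective modulo $\m_A$, with $M'$
flat. Then the map is injective, and $M$ and the cokernel are flat.
\end{lemma}
\begin{proof}
Lifts of a basis of $M/\m_AM$ generate $M$, and their images are part of a basis of
the free module $M'$.
\end{proof}

A deformation is \textit{normally flat} (along the origin) if all $\mO_A/\m^j\mO_A$
are flat. Equivalently, $I_A\cap\m^jP_A\to I_X\cap\m^j$ is onto for all $j$. If $X$ is
saturated, Lemma \ref{lem:flat} shows that multiplication by $t$ on $\gr\mO_A$ is then
injective, and bijective in large degrees. Hence $B_A=t^{-j}\m^j\mO_A$ is independent
of $j\gg0$. It is a ring containing $\mO_A$ and a flat deformation of $B_X$, and the
modules $t^iB_A/t^jB_A$ are flat. It is a product of local rings $B_{A,p}$,
$p\in\Gamma_X$.

The next proposition is a form of the principle of trivial negative tangents,
cf.\ \cite{Pi,IE,Je}. We include a proof, because our curves need not be
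quasi-homogeneous. For $v\in\k^n$ let $\partial_v$ be the corresponding constant
vector field.

\begin{prop}\label{prop:nf}
Let $X$ be saturated and let $J\subset S$ be the ideal of $\Gamma_X$. Suppose that
$\Hom_S(J,S/J)_{<0}$ consists of the maps $\partial_v$. Then every deformation of $X$
becomes normally flat after a translation $x\mapsto x+a$, $a\in\m_A^{\oplus n}$. If it is
already normally flat over $A'$, one can take $a=\ve v$.
\end{prop}
\begin{proof}
It suffices to prove the last statement. Choose $\vp_i\in I_X$, of order $d_i$, whose
initial forms generate $J$. They have lifts $\Phi_i=\Phi_i'+\ve h_i\in I_A$ with
$\Phi_i'\in\m^{d_i}P_A$ and $h_i\in P$. Suppose that $\nu=\max(d_i-\ord h_i)$ is positive,
and let $\bar h_i$ be the part of $h_i$ of degree $d_i-\nu$.

Consider a relation $\sum \bar a_i\vp_i^*=0$ of degree $e$. It lifts to a relation
$\sum a_i\vp_i=0$ with $a_i\in\m^{e-d_i}$. The map
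$\bigoplus\m^{e-d_i}P_{A'}\to I_{A'}\cap\m^eP_{A'}$ given by the $\Phi_i$ is a surjection
of flat modules, so the relation lifts further to $A'$. Thus there are lifts
$\hat a_i\in\m^{e-d_i}P_A$ with $\sum\hat a_i\Phi_i\in I_A\cap\ve P_A=\ve I_X$. The part of
degree $e-\nu$ gives $\sum\bar a_i\bar h_i\in J$. Therefore $\vp_i^*\mapsto\bar h_i$
defines an element of $\Hom(J,S/J)_{-\nu}$.

This element is zero if $\nu>1$. If $\nu=1$ it becomes zero after a translation by
$\ve v$. Subtracting elements of $\ve I_X$ from the $\Phi_i$ now lowers $\nu$, and we
continue until $\nu\leq0$.
\end{proof}

\begin{defn}
Let $C$ be a union of branches of $X$. Then $X$ \textit{freezes} $C$ if for every
deformation $X_A$ of $X$, over any $A$, the inclusion $C\subset X$ extends to a closed
embedding $C\times\Spec A\to X_A$ over $A$.
\end{defn}

\begin{lemma}\label{lem:complete}
If $X$ freezes $C$, then a formal deformation of $X$ over a complete local
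$\k$-algebra $\Lambda$ contains exactly one flat subfamily with special fibre $C$, and
this subfamily is trivial.
\end{lemma}
\begin{proof}
Over $A$, a flat quotient of $\mO_A$ with special fibre $\mO_C$ has the same
localisations as $\mO_A$ at the minimal primes of $C$. It embeds in their product by
Lemma \ref{lem:flat}, so it is unique. The trivial subfamilies over the Artinian
quotients of $\Lambda$ are therefore compatible. An automorphism of $\mO_C\otimes A$
which is the identity modulo $\m_A$ is the exponential of an element of
$\Der(\mO_C)\otimes\m_A$. Such automorphisms lift along surjections, so the
trivialisations can be chosen compatibly.
\end{proof}

\subsection{}\label{ssc:distraction}
We recall the distraction of a monomial ideal \cite{Ha}. For each variable $z_l$ of
$\k[z_1,\dots,z_{m-1}]$ fix distinct scalars $a_{l,0},a_{l,1},\dots$. To a monomial ideal
$\mathfrak a$ of finite colength associate the set
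\[
Z(\mathfrak a)=\{(a_{1,e_1},\dots,a_{m-1,e_{m-1}})\mid z^e\notin\mathfrak a\}
\subset\A^{m-1}\subset\P^{m-1}.
\]
Its homogeneous ideal is generated by the forms $\prod_l\prod_{i<e_l}(z_l-a_{l,i}z_0)$,
where $z^e$ runs through the generators of $\mathfrak a$. Modulo the non-zero divisor
$z_0$ this ideal becomes $\mathfrak a$, so both have the same graded Betti numbers.

\section{Lines in general position}

\subsection{}
Fix a reduced curve $Y\subset\P^m$, possibly empty. Put
\[
\sigma_d=\dim S_d,\qquad \tau_d=\sigma_d-\sigma_{d-1},\qquad
r_d=\sigma_{d-1}+\lfloor 2\tau_d/3\rfloor .
\]
As $m\geq3$, the difference $\sigma_d-r_d$ grows at least quadratically. So for large $d$
a subspace of $S_d$ of codimension $O(d)$, such as $I(Y)_d$, has dimension greater
than $r_d$.

We represent the points of a finite set $\Gamma\subset\P^m$ by vectors in $\k^n$, so that
forms restrict to functions on $\Gamma$. Call $\Gamma$ \textit{$d$-good} if it lies on no
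hypersurface of degree $d-1$ and imposes independent conditions on $I(Y)_d$. Define
\[
\Xi_d(\Gamma)=\Big\{\xi\in\bigoplus_{p\in\Gamma}\k^n/\k p\ \Big|\
\xi(f)\in S_{d-1}|_\Gamma\ \text{ for all } f\in I(Y\cup\Gamma)_d\Big\},
\]
where $\xi(f)$ is the function $p\mapsto\partial_{\xi_p}f(p)$. One should think of $\xi$
as moving each line $\k p$ to the parallel line $\xi_p+\k p$. The space $\Xi_d(\Gamma)$
contains the \textit{translations}, for which all $\xi_p$ come from one vector. Its
dimension is upper semicontinuous on the irreducible variety of $d$-good sets of a
given size.

\begin{thm}\label{thm:lines}
For all large $d$ and a general set $\Gamma$ of $r_d$ points, the space $\Xi_d(\Gamma)$
consists of translations.
\end{thm}

\subsection{}
We prepare the passage from $d$ to $d+1$. Let $H=\{x=0\}$ be a general hyperplane and
$\bar S=S/(x)$. Let $i\in\{0,2\}$ and $c=\deg Y+4$.

\begin{lemma}\label{lem:plane}
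For large $d$ a general set $\Delta\subset H$ of $r_{d+1}-r_d+i$ points has the following
properties.
\begin{enumerate}
\item No non-zero element of $\bar S_d$ vanishes on $\Delta$, and $(Y\cap H)\cup\Delta$
imposes independent conditions on $\bar S_{d+1}$.
\item A function $v$ on $\Delta$ with $v\bar S_1\subset\bar S_d|_\Delta$ lies in
$\bar S_{d-1}|_\Delta$.
\item Let $M\subset\bar S_{d+1}$ be the space of forms vanishing on $(Y\cap H)\cup\Delta$.
If $\xi=(\xi_p)_{p\in\Delta}$ is tangent to $H$ and $\xi(M)\subset\bar S_{d-c}|_\Delta$,
then $\xi=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose coordinates $z_0,\dots,z_{m-1}$ on $H$ with $z_0\neq0$ on $Y\cap H$, and let
$\mathfrak n=(z_1,\dots,z_{m-1})$. There are $w=\tau_{d+1}-\tau_d$ monomials of degree
$d+1$ in $z_1,\dots,z_{m-1}$, and $|\Delta|=\tau_d+2w/3+O(1)$. This gives (1). For (2)
and (3) it suffices, by semicontinuity, to give one example in which the spaces of
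forms and functions involved have their generic dimension. We use monomial ideals
with $\mathfrak n^{d+2}\subset\mathfrak a\subset\mathfrak n^{d+1}$. Then $Z(\mathfrak a)$ lies
on no hypersurface of degree $d$ and imposes independent conditions in degree $d+1$.

(2) At most $w/2$ monomials of degree $d+1$ have odd exponent in $z_1$. So we can
choose $\mathfrak a$ of colength $|\Delta|$ containing none of them. Take
$\Delta=Z(\mathfrak a)$ and set $z_0=1$. The function $v$ is given by a polynomial of
degree at most $d$, and its part $\bar v$ of degree $d$ satisfies
$\mathfrak n\bar v\subset\mathfrak a$. But for every monomial of degree $d$ the product
with $z_1$ or with $z_2$ lies outside $\mathfrak a$. Hence $\bar v=0$.

(3) Now take $\mathfrak a$ of colength $|\Delta|+\deg Y$. It has $w/3+O(1)$ monomials of
degree $d+1$. We can let these include $z_1^{d+1}$ and the $w/4+o(w)$ monomials whose
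exponent in $z_1$ is divisible by $4$. The ideal $\mathfrak b$ generated by
$\mathfrak a_{d+1}$ then contains $\mathfrak n^{d+4}$, so its relations are generated by
relations with coefficients of degree at most $4$.

Let the sequences $a_{l,j}$ begin with the coordinates of the points of $Y\cap H$. Then
$Y\cap H\subset Z(\mathfrak a)$ for large $d$, and we take
$\Delta=Z(\mathfrak a)\setminus Y$. The space $M$ generates the ideal of $Z(\mathfrak b)$.
No non-zero form of degree at most $d-\deg Y$ vanishes on $\Delta$, since its product
with $\deg Y$ suitable linear forms would vanish on $Z(\mathfrak a)$.

For $f\in M$ let $g_f\in\bar S_{d-c}$ represent $\xi(f)$. Given a relation
$\sum a_jf_j=0$ with $\deg a_j\leq4$, the form $\sum a_jg_{f_j}$ vanishes on $\Delta$ and
has degree at most $d-\deg Y$. So it is zero, and $f\mapsto g_f$ extends to a homomorphism
$I(Z(\mathfrak b))\to\bar S$ of negative degree. As the ideal has height $m-1\geq2$, this
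homomorphism vanishes. Thus $\xi$ annihilates the generators of the ideal of a reduced
set containing $\Delta$, and $\xi=0$.
\end{proof}

\begin{lemma}\label{lem:step}
Let $d$ be large, let $\Gamma'\subset\P^m$ be a general set of $r_d-i$ points and let
$\Delta\subset H$ be as above. Then $\Gamma=\Gamma'\cup\Delta$ is $(d+1)$-good, and for
every $\xi\in\Xi_{d+1}(\Gamma)$:
\begin{enumerate}
\item the function $u(p)=x(\xi_p)$ on $\Delta$ is constant;
\item the restriction $\xi|_{\Gamma'}$ lies in $\Xi_d(\Gamma')$;
\item if $u=0$ and $\xi|_{\Gamma'}=0$, then $\xi=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
A form of degree $d$ vanishing on $\Gamma$ is divisible by $x$, and then zero, since
$\Gamma'$ is $d$-good. The forms in $xI(Y)_d$ take arbitrary values on $\Gamma'$, and for
large $d$ every element of $\bar S_{d+1}$ vanishing on $Y\cap H$ lifts to $I(Y)_{d+1}$.
This shows that $\Gamma$ is $(d+1)$-good and that $I(Y\cup\Gamma)_{d+1}\to M$ is onto.

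(1) Put $U=I(Y\cup\Gamma')_d$. For $f\in U$ we have $\xi(xf)=uf$ on $\Delta$, so
\begin{equation}\label{eq:u}
uU\subset\bar S_d|_\Delta .
\end{equation}
We claim that only constant functions satisfy \eqref{eq:u}. It is enough to prove this
for one set $\Gamma'$ imposing independent conditions on $I(Y)_d$.

Fix $q_1,q_2\in I(Y)$ of the same degree $e_0$, independent of $d$ and coprime on $H$.
Let $e=d-e_0-1$, take general linear forms $l_0,\dots,l_e$ and put
$G_a=\prod_{b\neq a}l_b$. The $G_a$ are the maximal minors of a bidiagonal matrix. They
generate an unmixed and generically reduced ideal, namely that of the union $Z$ of the
linear spaces $l_a=l_b=0$. So $\dim I(Z)_d\leq(e+1)\sigma_{e_0+1}=O(d)$, and we can choose
$\Gamma'$ inside $Z$. Then $U$ contains $q_jG_aS_1$.

By Lemma \ref{lem:plane}(2) there are $h_{ja}\in\bar S_{d-1}$ with $uq_jG_a=h_{ja}$ on
$\Delta$. The equations $l_ah_{ja}=l_bh_{jb}$ hold on $\Delta$ and have degree $d$, so they
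hold on $H$. Hence $h_{ja}=h_jG_a$ with $\deg h_j=e_0$. The general set $\Delta$ avoids the
zeros of the $l_a$ and $q_j$, so $uq_j=h_j$ on $\Delta$. Then $h_1q_2=h_2q_1$ on $\Delta$,
and therefore on $H$. As $q_1$ and $q_2$ are coprime, $h_1$ is a constant multiple
of $q_1$, and $u$ is constant.

(2) After subtracting a translation we have $u=0$. For $f\in U$ the form of degree $d$
representing $\xi(xf)$ vanishes on $\Delta$, so it equals $xg$ for some $g\in S_{d-1}$. On
$\Gamma'$ this gives $\xi(f)=g$.

(3) Let $W\subset\bar S_d$ be the image of $I(\Gamma')_d$. The hypotheses say that
$\xi|_\Delta$ is tangent to $H$, and they imply $\xi(M)\subset W|_\Delta$. To see that this
forces $\xi|_\Delta=0$ we specialise $\Gamma'$ in another way. Take a smooth hypersurface
$\{q=0\}\subset H$ of degree $c$ missing $\Delta$. Put $\tau_d-\tau_{d-c}=o(\tau_d)$ points of
$\Gamma'$ in general position on it, and leave the others general in $\P^m$. More than
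$\sigma_{d-1}$ points remain general. So $\Gamma'$ imposes independent conditions on $S_d$ and
$I(\Gamma')_d\to\bar S_d$ is injective, which means that $W$ varies regularly near this
$\Gamma'$. Here $W\subset q\bar S_{d-c}$, and Lemma \ref{lem:plane}(3) applies to the vectors
$\xi_p/q(p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lines}]
Let $\kappa_d$ be the dimension of $\Xi_d$ for $r_d$ general points. Consider the
irreducible variety of triples $(H,\Gamma',\Delta)$, where $\Gamma'$ is $d$-good with $r_d$
points, $\Delta\subset H$, and $\Gamma'\cup\Delta$ is $(d+1)$-good with $r_{d+1}$ points. The
dimension of
\[
E=\{\xi\in\Xi_{d+1}(\Gamma'\cup\Delta)\mid\xi|_{\Gamma'}\in\Xi_d(\Gamma')\}
\]
is upper semicontinuous. By Lemma \ref{lem:step}(2) with $i=0$ it is at least $\kappa_{d+1}$
for the general triple, hence for all triples.

Now start from the configuration of Lemma \ref{lem:step} with $i=2$, and count two of the
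points in $H$, say $p_1$ and $p_2$, as points of $\Gamma'$. This gives a triple in which
$\Gamma'$ is a general set of $r_d$ points and $H$ is a general hyperplane through two of
them. By parts (1) and (3) of the lemma, restriction embeds $E$ in the subspace of
$\Xi_d(\Gamma')$ defined by $x(\xi_{p_1})=x(\xi_{p_2})$. Therefore $\kappa_{d+1}\leq\kappa_d$.

For all large $d$ equality holds. Then every $\xi\in\Xi_d(\Gamma')$ satisfies
$x(\xi_{p_1})=x(\xi_{p_2})$ for the general linear form $x$ vanishing at $p_1$ and $p_2$, so
for all such forms. This says that the lines $\xi_{p_1}+\k p_1$ and $\xi_{p_2}+\k p_2$ meet.
By symmetry any two of the lines $\xi_p+\k p$ meet. No three of them are coplanar, so they
pass through one point, and $\xi$ is a translation.
\end{proof}

\section{Adding complete intersections}\label{sec:ci}

\subsection{}\label{ssc:data}
The input for this section is an integer $N\geq1$, a curve singularity $K$, a finite
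cover of the set $T$ of its tangent directions by non-empty subsets $T_\alpha$, and
elements $f_\alpha\in\m$. Let $K_\alpha$ be the union of the branches of $K$ with tangent
direction in $T_\alpha$. We assume:
\begin{enumerate}
\item[(H1)] the product of the forms $f_\alpha^*$ is square-free;
\item[(H2)] $f_\alpha$ vanishes on $K_\alpha$, and at each $p\in T_\alpha$ the ideal of
$\Gamma_K$ is generated by $f_\alpha^*$ and $m-1$ other elements.
\end{enumerate}

\begin{thm}\label{thm:persist}
There is a saturated curve singularity $X\supset K$, whose other branches have tangent
directions outside $T$, with the following properties. Every deformation of $X$ is
normally flat after a translation. For every normally flat deformation, each $f_\alpha$
has a lift $\wt f_\alpha\in\m^{\ord f_\alpha}P_A$ whose image in $B_{A,p}$ is divisible by
$t^{\ord f_\alpha+N}$ for all $p\in T_\alpha$.
\end{thm}

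\subsection{The construction}
For large $b$ let $Y_\alpha\subset\P^m$ be cut out by $f_\alpha^*$ and $m-2$ general forms of
degree $b$ vanishing on $\Gamma_{K_\alpha}$. By Bertini's theorem and (H1), the $Y_\alpha$ are
reduced curves with $Y_\alpha\cap T=T_\alpha$, and they meet each other only in $T$. So there
is an integer $\mu$ such that the ideals
\begin{equation}\label{eq:mu}
\mI_{\Gamma_K}\qquad\text{and}\qquad
\mI_{Y_\alpha}^2+\prod_{\beta\neq\alpha}\mI_{Y_\beta}^2
\end{equation}
have colength at most $\mu$ at each $p\in T$. In particular they contain $\m_p^\mu$. The same
$\mu$ works for all larger $b$. Indeed, multiplying the chosen forms by a power of $t$ does not
change these ideals at $p$, and colength is upper semicontinuous.

Choose $c$ so large that $S_c\to\bigoplus_{p\in T}\mO_{\P^m,p}/\m_p^\mu$ is onto and that
the above applies to
\[
b=c+m+N-1 .
\]
Fix the curves $Y_\alpha$ for this $b$, with union $Y$. Let $\mY_\alpha$ be the scheme defined
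by $\mI_{Y_\alpha}^2$, and $\mY=\bigcup\mY_\alpha$. Now take $d$ large with respect to all these
data. In particular, we want $S_j\to H^0(\mO_\mY(j))$ to be onto for $j\geq d$, and Theorem
\ref{thm:lines} to hold for $Y$.

Let $\Gamma_\alpha$ be the intersection of $Y_\alpha$ with a general hypersurface of degree
$d-c$ containing $\Gamma_{K_\alpha}$. By (H2) it is the disjoint union of $\Gamma_{K_\alpha}$ and
reduced points outside $T$. Its ideal $J_\alpha$ is generated by the initial forms of elements
\[
f_{\alpha1}=f_\alpha,\ f_{\alpha2},\ \dots,\ f_{\alpha m}\in I_{K_\alpha}
\]
of orders $\ord f_\alpha,b,\dots,b,d-c$. These define a complete intersection $W_\alpha$ whose
tangent cone has coordinate ring $R_\alpha=S/J_\alpha$. By Nakayama's lemma the blow-ups of
$W_\alpha$ and $K$ coincide at the points of $T_\alpha$. At its other points the blow-up of
$W_\alpha$ is smooth. So $W_\alpha$ is reduced and saturated.

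By local duality the module $\bigoplus_jH^0(\mO_{\Gamma_\alpha}(j))/R_\alpha$ has its socle in
the single degree
\begin{equation}\label{eq:socle}
a_\alpha=\sum_i\ord f_{\alpha i}-m-1\geq d+N-1,
\end{equation}
and it vanishes in higher degrees.

Finally let $\Gamma$ be a general set of $r_d$ points. It imposes independent conditions on
$I(\mY)_j$ for $j\geq d$. We define $X$ as the union of the curves $W_\alpha$ and the cone
over $\Gamma$. The blow-up of $X$ agrees with that of $W_\alpha$ at the points of
$\Gamma_\alpha$, so $\Gamma_X=\Gamma\cup\bigcup\Gamma_\alpha$. Let $J$ be the ideal of $\Gamma_X$.
It contains no forms of degree less than $d$.

\begin{lemma}\label{lem:glue}
Let $j\geq d$, and let $\vp_\alpha\in S_j$ be forms such that $\vp_\alpha=\vp_\beta$ on
$\Gamma_\alpha\cap\Gamma_\beta$. Fix an index $\gamma$. There is a form $\vp\in S_j$ with
arbitrarily prescribed values on $\Gamma$, such that $\vp-\vp_\alpha\in J_\alpha$ for all
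$\alpha$ and $\vp-\vp_\gamma\in J_\gamma^2$.
\end{lemma}
\begin{proof}
Choose $\psi\in S_j$ which at each $p\in T$ agrees modulo $\m_p^\mu$ with some $\vp_\alpha$
such that $p\in T_\alpha$, using $\alpha=\gamma$ whenever possible. At the points of $T_\alpha$ the
difference $\vp_\alpha-\psi$ lies in the ideal of $\Gamma_\alpha$. The generators of $J_\alpha$
have degree at most $j-c$. By the choice of $c$ we can therefore change each $\vp_\alpha$,
$\alpha\neq\gamma$, by an element of $J_\alpha$ to achieve $\vp_\alpha\equiv\psi$ modulo
$\m_p^\mu$ for all $p\in T_\alpha$.

By \eqref{eq:mu} the section $\vp_\alpha-\psi$ of $\mO_{\mY_\alpha}(j)$ now extends by zero to
$\mY$. Add all these extensions to $\psi$ and lift the result to a form $\vp$. Then
$\vp=\vp_\alpha$ on $\mY_\alpha$. The square of a complete intersection ideal is unmixed, so
$\vp-\vp_\alpha\in I(Y_\alpha)^2\subset J_\alpha^2$. The values on $\Gamma$ are adjusted by an
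element of $I(\mY)_j$.
\end{proof}

In particular, for every $\alpha$,
\begin{equation}\label{eq:conormal}
J_d\longrightarrow(J_\alpha/J_\alpha^2)_d=\bigoplus_i(R_\alpha)_{d-\ord f_{\alpha i}}
\quad\text{is onto.}
\end{equation}

\subsection{Deformations of $X$}
The next two propositions prove Theorem \ref{thm:persist}.

\begin{prop}\label{prop:tnt}
The curve $X$ satisfies the hypotheses of Proposition \ref{prop:nf}.
\end{prop}
\begin{proof}
Suppose that $\psi\in P$ has its image in $t^jB_X$, with $j\geq d$. As $W_\alpha$ is saturated,
the class of $\psi$ in $H^0(\mO_{\Gamma_X}(j))$ is given on each $\Gamma_\alpha$ by a form. By
Lemma \ref{lem:glue} it is given by one form on all of $\Gamma_X$. Subtracting this form moves
$\psi$ into $t^{j+1}B_X$. Starting from a form in $J$ and repeating this step, we get an element
of $I_X$ with that initial form. So $X$ is saturated.

Let $\theta\in\Hom(J,S/J)_{-1}$. At each point $p\in\Gamma$ it is given by a vector
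$\xi_p\in\k^n/\k p$. As $I(Y\cup\Gamma)\subset J$, we have $\xi\in\Xi_d(\Gamma)$. By Theorem
\ref{thm:lines} we may assume, after subtracting some $\partial_v$, that $\xi=0$. For $f\in J_d$
the form $\theta(f)$ has degree $d-1$ and vanishes on $\Gamma$, so it is zero. By
\eqref{eq:conormal}, $\theta$ then vanishes at the points of each $\Gamma_\alpha$ as well. Since
$S/J$ has positive depth, $\theta=0$.

Let $\theta$ have degree $-2$, and let $x$ be a linear form vanishing at two points of $\Gamma$.
Then $x\theta=\partial_v$ with $v$ proportional to both points, so $x\theta=0$. Such forms span
$S_1$, hence $\theta=0$. Multiplication by linear forms now shows that all lower degrees vanish too.
\end{proof}

\begin{prop}\label{prop:lift}
Consider a normally flat deformation of $X$ and put
$B_{A,\alpha}=\prod_{p\in\Gamma_\alpha}B_{A,p}$. Each $f_{\alpha i}$, of order $d_i$ say, has a lift
$E_i\in\m^{d_i}P_A$ whose image lies in $t^{d_i+N}B_{A,\alpha}$.
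\end{prop}
\begin{proof}
By induction there are lifts $E_i\in\m^{d_i}P_A$ which have this property over $A'$. Write $B$ for
$B_{W_\alpha}$. Then $E_i\equiv\ve\eta_i$ modulo $t^{d_i+N}B_{A,\alpha}$, with $\eta_i\in t^{d_i}B$.
Suppose that $\eta_i\in t^{d_i+l}B$ for all $i$, where $0\leq l<N$. We show how to increase $l$.
Let $\bar\eta_i\in H^0(\mO_{\Gamma_\alpha}(d_i+l))$ be the class of $\eta_i$.

The map
\[
\m^dP_{A'}\Big/\Big(\sum_i\m^{d-d_i}E_iP_{A'}+\m^{d+N}P_{A'}\Big)\longrightarrow
t^dB_{A',\alpha}/t^{d+N}B_{A',\alpha}
\]
is injective. On the special fibre this holds because the $f_{\alpha i}^*$ generate $J_\alpha$,
and over $A'$ it follows from Lemma \ref{lem:flat}. Let $\vp\in I_X$ have order $d$, and lift it to
$\Phi\in I_A\cap\m^dP_A$. By the injectivity just shown,
\[
\Phi\equiv\sum U_iE_i+\ve\psi\pmod{\m^{d+N}P_A},\qquad U_i\in\m^{d-d_i}P_A,\quad\psi\in\m^d .
\]
Let $u_i\in P$ be the reduction of $U_i$, and $\bar u_i$ its part of degree $d-d_i$. As $\Phi$
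vanishes in $B_{A,\alpha}$, we get $\sum u_i\eta_i+\psi\in t^{d+N}B$. Hence the image of $\psi$ lies in
$\mO_{W_\alpha}\cap t^{d+l}B=\m^{d+l}\mO_{W_\alpha}$, and
\[
\sum\bar u_i\bar\eta_i\in(R_\alpha)_{d+l}.
\]
We have $\vp^*=\sum\bar u_if_{\alpha i}^*$. So by \eqref{eq:conormal} the classes of the $\bar u_i$ in
$R_\alpha$ can be prescribed arbitrarily, and $S_{d-d_i}\bar\eta_i\subset R_\alpha$ for each $i$. As
$d+l\leq a_\alpha$, the description of the socle in \eqref{eq:socle} gives $\bar\eta_i\in R_\alpha$.
Subtracting from each $E_i$ the product of $\ve$ with a form representing $\bar\eta_i$ increases $l$.
\end{proof}

\section{Curves over number fields}

\begin{thm}\label{thm:main}
Let $n\geq4$. A reduced curve singularity $C\subset(\A^n,0)$ is defined over $\Qb$ if and only
if there is a reduced curve singularity $X\subset(\A^n,0)$ which freezes $C$.
\end{thm}

We first assume that $C$ is defined over $\Qb$ and construct $X$. The converse is proved
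in \ref{ssc:converse}.

\subsection{}
A curve which freezes $C$ also freezes every union of branches of $C$, so we may enlarge $C$.
The images of the parametrisations and of their conjugates form an algebraic curve, with radical
ideal $\mathfrak a\subset\Q[x]$. For large $e\geq2$ take $m$ general integral linear combinations
$g_1,\dots,g_m$ of integral generators of $\mathfrak a\cap(x)^e$. Their initial forms have degree $e$
and form a regular sequence. By Bertini's theorem the $g_j$ define a curve which is reduced outside
the origin, hence reduced. We replace $C$ by this curve, which is saturated. After a rational linear
change of coordinates $x_0$ has no zero on $\Gamma_C$.

Let $\mathfrak d\subset P$ be the ideal of maximal minors of the Jacobian matrix of
$g=(g_1,\dots,g_m)$. Choose $\kappa\geq1$ and $N\geq3\kappa$ with
\begin{equation}\label{eq:N}
\m^\kappa\subset\mathfrak d+(g),\qquad \m^N\mO_C=t^NB_C .
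\end{equation}

We break the equations $g_j=0$ up into elementary steps. Put $z_0=1$ and $z_{i+1}=2+x_i$ for
$0\leq i\leq m$. Write each $g_j=0$ as an equality between two non-zero polynomials in
$z_1,\dots,z_n$ with positive integer coefficients, and name all intermediate results in their
evaluation. This gives $z_0,\dots,z_s\in\Z[x]$ and a list of relations of the types
\begin{equation}\label{eq:rel}
z_i=z_j,\qquad z_i+z_j=z_l,\qquad z_iz_j=z_l .
\end{equation}
They hold in $\mO_C$. Conversely, a solution of \eqref{eq:rel} with $z_0=1$ in any commutative ring
satisfies $g(z_1-2,\dots,z_n-2)=0$. By introducing copies we arrange that the indices in each relation
are distinct, and non-zero for the last two types.

\subsection{The hypersurfaces}
Take $D>\max(N,e)$ and general forms $\lambda_{ij}$ of degree $D-e$, and put
\[
F_i=x_0^Dz_i+\sum_j\lambda_{ij}g_j,\qquad 0\leq i\leq s .
\]
Each $F_i$ has order $D$, and $F_i/F_0=z_i$ on $C$. The elements $f_\alpha$ are the following,
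each taken once up to sign:
\begin{itemize}
\item all $F_i$ and all differences $F_i-F_j$;
\item $F_i+F_j-F_l$ for each sum, and $F_iF_j-F_0F_l$ for each product in \eqref{eq:rel};
\item $\Theta_i=F_i-z_iF_0$ for $1\leq i\leq n$; its initial form is $F_i^*-2F_0^*$.
\end{itemize}
At a point outside $\Gamma_C$ the vector $(F_0^*,\dots,F_s^*)$ is a surjective affine function of the
$\lambda_{ij}$, and $\Gamma_C$ has codimension $m\geq3$. So by Bertini's theorem the preimage under
$(F_0^*,\dots,F_s^*)$ of a given reduced cone of codimension one or two is generically reduced of the
same codimension, and any three of the $F_i^*$ form a regular sequence. In particular (H1) holds.

Consider the following triples $(f;u,v)$, where in (c) and (d) the indices come from the sums and
products in \eqref{eq:rel}:
\begin{enumerate}
\item[(a)] $(F_i-F_j;\ F_i,\ F_j)$ for $i\neq j$;
\item[(b)] $(F_i-F_j;\ F_i-F_0,\ F_j-F_0)$ for distinct $i,j\neq0$;
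\item[(c)] $(F_i+F_j-F_l;\ F_i,\ F_j-F_l)$ and $(F_i+F_j-F_l;\ F_j,\ F_i-F_l)$;
\item[(d)] $(F_iF_j-F_0F_l;\ F_iF_j,\ F_0F_l)$ and\\
$(F_iF_j-F_0F_l;\ F_i(F_j-F_l),\ F_l(F_i-F_0))$;
\item[(e)] $(\Theta_i;\ F_i,\ F_0)$.
\end{enumerate}
In each triple $f$, $u$ and $v$ have the same order, $D$ or $2D$, and $f=a_0u+b_0v$ with units
$a_0,b_0\in P$. The scheme $u^*=v^*=0$ is a reduced complete intersection of dimension $m-2\geq1$.
Choose a finite set of general points on its components, so large that every form of degree less than
$2D+N$ vanishing on the set lies in $(u^*,v^*)$. We take these sets disjoint from each other and from
$\Gamma_C$. At such a point $p$ the strict transforms of $u$ and $v$ define a scheme which is smooth over
$\k[[t]]$. So there is a smooth branch on $u=v=0$ with tangent direction $p$.

Let $K$ be the union of $C$ and one such branch for each $p$. We put $p$ into $T_\alpha$ if $f_\alpha$
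is $f$, or the factor of $u$, or the factor of $v$, that vanishes on the branch. The initial forms of
these three have non-zero differential at $p$. We also put all points of $\Gamma_C$ into $T_\alpha$ if
$f_\alpha$ is one of the $\Theta_i$ or corresponds to a relation in \eqref{eq:rel}. Such an $f_\alpha$
vanishes on $C$. It involves some $F_l$, $l\neq0$, linearly with coefficient $\pm1$ or $-F_0$, and $F_0^*$
has no zero on $\Gamma_C$. As the $\lambda_{lj}$ are general, $f_\alpha^*$ is one of $m$ local generators
of the ideal $(g_1^*,\dots,g_m^*)$ at each point of $\Gamma_C$. So (H2) holds.

Let $X$ be the curve provided by Theorem \ref{thm:persist} for these data.

\subsection{Von Staudt's constructions}
Consider a deformation of $X$ over $A$. We may assume that it is normally flat, and we have lifts
$\wt f_\alpha$ as in Theorem \ref{thm:persist}. For a product of $f_\alpha$'s we use the product of the
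lifts. Put $B_{A,C}=\prod_{p\in\Gamma_C}B_{A,p}$; this is a flat deformation of $B_C$.

\begin{lemma}\label{lem:staudt}
There are lifts $y_0,\dots,y_m\in P_A$ of $x_0,\dots,x_m$ such that the image of each $g_j(y)$ lies in
$t^NB_{A,C}$.
\end{lemma}
\begin{proof}
Let $(f;u,v)$ be a triple, of order $o$, and let $B'$ be the product of the rings $B_{A,p}$ at the points
chosen for it. By the choice of these points the map
\[
\m^oP_A/\big((\wt u,\wt v)+\m^{o+N}P_A\big)\longrightarrow t^oB'/t^{o+N}B'
\]
is injective on the special fibre, so it is injective by Lemma \ref{lem:flat}. It sends $\wt f$ to zero.
Therefore
\begin{equation}\label{eq:triple}
\wt f\equiv a\wt u+b\wt v\pmod{\m^{o+N}P_A}.
\end{equation}
The forms $u^*,v^*$ have no relation with coefficients of degree less than $N$. So $a,b$ reduce to $a_0,b_0$
modulo $\m^N$, and we may take them to be lifts of $a_0,b_0$.

Likewise three distinct $F_i^*$ have no relation with coefficients of degree less than $N$, and neither do
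$F_i^*F_j^*$, $F_i^*F_l^*$, $F_0^*F_l^*$ in case (d). By Lemma \ref{lem:flat} we may therefore compare
coefficients modulo $\m^NP_A$ in a congruence like \eqref{eq:triple} between the corresponding three lifts.

Write $\approx$ for equality up to a unit, modulo $\m^{o+N}P_A$. By (a) we can multiply each $\wt F_i$,
$i\neq0$, by a unit lifting $1$ in such a way that $(F_i-F_0)^\sim\approx\wt F_i-\wt F_0$. For $i,j\neq0$ the
triple (b) now gives
\[
(F_i-F_j)^\sim\equiv a(\wt F_i-\wt F_0)-b(\wt F_j-\wt F_0)
\]
with units $a,b$. By (a) the coefficient of $\wt F_0$ vanishes, so $a\equiv b$. Hence
$(F_i-F_j)^\sim\approx\wt F_i-\wt F_j$ for all $i,j$. For a sum, the two triples (c) give
\[
(F_i+F_j-F_l)^\sim\equiv a\wt F_i+b(\wt F_j-\wt F_l)\equiv a'\wt F_j+b'(\wt F_i-\wt F_l),
\]
so $a\equiv b'\equiv b$ and $(F_i+F_j-F_l)^\sim\approx\wt F_i+\wt F_j-\wt F_l$. For a product, the two
triples (d) give
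\[
(F_iF_j-F_0F_l)^\sim\equiv a\wt F_i\wt F_j-b\wt F_0\wt F_l
\equiv a'\wt F_i(\wt F_j-\wt F_l)+b'\wt F_l(\wt F_i-\wt F_0),
\]
so $a\equiv a'\equiv b'\equiv b$ and $(F_iF_j-F_0F_l)^\sim\approx\wt F_i\wt F_j-\wt F_0\wt F_l$.

In $B_{A,C}$ the element $\wt F_0/t^D$ is a unit, so we can define $\wt z_i=\wt F_i/\wt F_0\in B_{A,C}$. The lift
of an $f_\alpha$ belonging to a relation is divisible by $t^{\ord f_\alpha+N}$ in this ring. By the above, the
$\wt z_i$ therefore satisfy \eqref{eq:rel} modulo $t^N$. Finally (e) gives, for $1\leq i\leq n$, a congruence
$a\wt z_i+b\equiv0$ modulo $t^N$, where $a,b\in P_A$ lift $1$ and $-z_i$. We put $y_{i-1}=-b/a-2$.
\end{proof}

\begin{prop}
The curve $X$ freezes $C$.
\end{prop}
\begin{proof}
The image of $g_j(y)$ vanishes modulo $\m_A$, so by flatness it lies in $\m_At^NB_{A,C}$. By \eqref{eq:N} and
Nakayama's lemma, $\m^NP_A$ maps onto $t^NB_{A,C}$. Hence there are $\rho_j\in\m_A\m^NP_A$ such that
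$g_j(y)+\rho_j$ vanishes in $B_{A,C}$. The map $P_A/(g(y)+\rho)\to B_{A,C}$ is injective by Lemma
\ref{lem:flat}, so
\[
I_A\subset(g(y)+\rho).
\]
It remains to show that the ideal on the right defines a trivial deformation of $C$.

By the same lemma $P_A/\m^2P_A\to B_{A,C}/t^2B_{A,C}$ is injective, so $g_j(y)\in\m^2P_A$. Thus $g$ and its
Jacobian matrix vanish at the point $y(0)\in\m_A^{\oplus n}$. By \eqref{eq:N} every product of $\kappa$
coordinates of $y(0)$ is zero. As $\m P_A=(y-y(0))$, it follows that $\m^NP_A\subset(y)^{2\kappa}$.

We now take the $y_i$ as coordinates and call them $x_i$ again. Then
$\rho_j\in\m_A(\mathfrak d^2+(g))P_A$. After multiplying the vector $g+\rho$ by an invertible matrix we
may assume that $\rho=\sum\delta_i\delta_j\rho_{ij}$, where the $\delta_i$ are the maximal minors of the
Jacobian matrix $dg$ and the vectors $\rho_{ij}$ have entries in $\m_AP_A$.

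We conclude with Tougeron's argument \cite{To}. There are matrices $M_j$ with $dg\,M_j=\delta_j\cdot\mathrm{id}$.
For $\zeta=\sum\delta_i\zeta_i$, where the vectors $\zeta_i$ have entries in $\m_AP_A$, Taylor's formula gives
\[
g(x+\zeta)-g(x)=\sum\delta_i\,dg\,\zeta_i+\sum\delta_i\delta_jQ_{ij},
\]
with $Q_{ij}$ of order at least two in the $\zeta_l$. The system $\zeta_i=\sum_jM_j(\rho_{ij}-Q_{ij})$ is solved by
iteration, as $\m_A$ is nilpotent. The automorphism $x\mapsto x+\zeta$ then takes $g$ to $g+\rho$.
\end{proof}

\subsection{The converse}\label{ssc:converse}
Suppose that $X$ freezes a singular curve $C$. Let $\overline\mO=\prod\k[[t_i]]$ be the normalisation of
$\mO_C$, and choose $c$ with $\mathfrak c=\prod(t_i^c)\subset\mO_C$. Then $\mO_C/\mathfrak c$ is a point $z$ of a
Grassmannian of subspaces of $\overline\mO/\mathfrak c$. The algebraic group $G$ of substitutions
$t_i\mapsto t_i\cdot(\text{unit})$ acts on this Grassmannian, and the points of the orbit $Gz$ describe rings
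isomorphic to $\mO_C$. Let $Z$ be the smallest closed subvariety over $\Qb$ containing $z$. Let
$\lambda_1,\dots,\lambda_q\in\k$ be a transcendence basis of its function field $\Qb(z)$.

Put $\Lambda=\k[[s_1,\dots,s_q]]$. By Hensel's lemma there is a homomorphism of $\Qb$-algebras
$\sigma\colon\k\to\Lambda$ which is the identity modulo $(s)$ and satisfies $\sigma(\lambda_i)=\lambda_i+s_i$.
It extends to a ring automorphism of $\Lambda[[x]]$ fixing the $s_i$ and the $x_i$. Applying it to the trivial
families we obtain flat deformations $C^\sigma\subset X^\sigma$ of $C\subset X$ over $\Lambda$. By Lemma
\ref{lem:complete} the family $C^\sigma$ is trivial.

A trivialisation extends to the normalisation $\prod\Lambda[[t_i]]$. It preserves the radical of the conductor,
which is $\prod(t_i)$. Hence $\sigma(z)\in G(\Lambda)z$. But $\sigma(z)$ lies over the generic point of $Z_\k$,
because the $\lambda_i+s_i$ are algebraically independent over $\k$. So the locally closed set $Gz$ contains a
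dense open subset of $Z_\k$, and therefore a point defined over $\Qb$. The corresponding subring of $\overline\mO$
is isomorphic to $\mO_C$ and has generators which are polynomials over $\Qb$. This completes the proof of Theorem
\ref{thm:main}. \qed

\section{Base spaces}
Two complete local $\k$-algebras are \textit{smoothly equivalent} if they become isomorphic after adjoining
power series variables. An incidence scheme parametrises configurations of distinct points and distinct lines in
$\P^2$ with prescribed incidences and non-incidences. We use Mn\"ev's theorem in scheme-theoretic form
\cite[Thm.~1.14]{La}, \cite[Thm.~3.1]{Va}: up to smooth morphisms, every singularity of finite type over $\Z$
occurs on an incidence scheme.

\begin{thm}\label{thm:murphy}
Let $Z$ be a scheme of finite type over $\Q$ and let $z\in Z(\k)$. There is a union $X$ of lines through the origin
in $\A^4$ whose versal base space is smoothly equivalent to the completion of $Z_\k$ at $z$.
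\end{thm}
\begin{proof}
Take a plane configuration at which the incidence scheme has the given singularity. We may discard points lying on
none of the lines. Regard the plane as the target of the projection from a point $o\in\P^3$. Let $T$ consist of $o$
and one lift of each point of the configuration. Let $f_\alpha=0$ be the planes over its lines, and let $T_\alpha$ be the
set of points of $T$ on $f_\alpha=0$. The functor $\mathcal E$ of deformations of these points and planes, preserving
incidences, differs from that of the plane configuration only by smooth factors.

Apply Section \ref{sec:ci} with $N=1$ to the cone $K$ over $T$, taking all $f_{\alpha i}$ homogeneous. Then $X$ is a
union of lines, and $a_\alpha=d$ in \eqref{eq:socle}. By Lemma \ref{lem:glue} the set $\Gamma_X$ imposes independent
conditions on $S_j$ for $j>d$.

Use $t$ as a parameter on the lines. Let $\mathcal D(A)$ be the set of families of arcs $x=t\gamma_p(t)$, $p\in\Gamma_X$,
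deforming the lines, such that the $\gamma_p$ are polynomials of degree at most $d$ and the evaluation map
$S_d\otimes A\to A^{\Gamma_X}$ at the points $\gamma_p(0)$ has flat cokernel. This functor is pro-represented by a
Noetherian complete local ring. It suffices to construct smooth maps from $\mathcal D$ to $\Def_X$ and to $\mathcal E$.

An element of $\mathcal D(A)$ defines a map $P_A\to A[[t]]^{\Gamma_X}$, which sends $\m^jP_A$ onto the multiples of $t^j$
for $j>d$. Each form in $J_j$ lifts to a form vanishing at the points $\gamma_p(0)$. After a correction in
$\m_A\m^{j+1}P_A$ the lift vanishes on the arcs. By Lemma \ref{lem:flat} these lifts generate the kernel, and the image
of $P_A$ is a normally flat deformation of $X$. This defines $\mathcal D\to\Def_X$.

Given an element of $\mathcal D(A')$ and an extension of its image to $A$, we embed the extension and make it normally
flat by a translation $\ve v$ (Propositions \ref{prop:nf} and \ref{prop:tnt}). Then $B_A=A[[t]]^{\Gamma_X}$ provides arcs
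lifting the given ones. The cokernel in degree $d$ is flat by Lemma \ref{lem:flat}, applied to $\gr_d\mO_A$. Truncating
the arcs changes the coordinates by elements of $\ve t^{d+2}B_X\subset\m^2\mO_A$, and leaves the subring $\mO_A$
unchanged. So $\mathcal D\to\Def_X$ is smooth.

By Proposition \ref{prop:lift} the points $\gamma_p(0)$, $p\in\Gamma_\alpha$, are zeros of lifts of the three forms
$f_{\alpha i}$. In particular they lie in a plane, which is unique as $\Gamma_\alpha$ spans a plane. This defines
$\mathcal D\to\mathcal E$.

Suppose we have an element of $\mathcal D(A')$ and an extension of its configuration to $A$. As $T$ imposes independent
conditions in degrees at least $c$, the lifts of $f_{\alpha2}$ and $f_{\alpha3}$ over $A'$ extend to forms over $A$ vanishing
at the deformed points of $T_\alpha$. Together with the deformed plane they define a deformation of the reduced complete
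intersection $\Gamma_\alpha$, and so extend its remaining points. We extend the points of $\Gamma$ and the higher
coefficients of all arcs arbitrarily. Let $Q$ and $Q_\alpha$ be the cokernels of evaluation in degree $d$ on the deformations
of $\Gamma_X$ and $\Gamma_\alpha$. Each $Q_\alpha$ is flat, as the coordinate ring of the deformed complete intersection is.
The map $Q\to\bigoplus Q_\alpha$ is injective on the special fibre by Lemma \ref{lem:glue}. So $Q$ is flat by Lemma
\ref{lem:flat}, and $\mathcal D\to\mathcal E$ is smooth.
\end{proof}

\section{Generic curves}
We return to the question in the Introduction. As in \cite[Sect.~5]{St}, a singularity is \textit{generic} if it
occurs in the fibre over the generic point of a component of a versal base space.

\begin{cor}\label{cor:generic}
Let $n\geq4$. Every reduced curve singularity $C\subset(\A^n,0)$ defined over $\Qb$ is a union of branches of a generic
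curve singularity of embedding dimension $n$. In particular, generic singularities with singular branches exist in every
embedding dimension $n\geq4$, and every numerical semigroup is the value semigroup of a branch of a generic singularity.
\end{cor}
\begin{proof}
Let $X$ be the curve constructed for Theorem \ref{thm:main}. By Lemma \ref{lem:complete} its formal versal deformation
contains the constant family with fibre $C$. So the fibre over the generic point of any component contains $C$, with
scalars extended. The family is normally flat along a section and $I_X\subset\m^2$, so the fibre has embedding dimension
$n$ at this section. The origin of $C$ lies on the section, because in the proof of the theorem the two differ by a vector
whose coordinates are nilpotent of order at most $\kappa$, independently of $A$. For the last two statements take for $C$
an ordinary cusp and a monomial curve, respectively.
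\end{proof}

Over the complex numbers, Artin approximation \cite{Ar} replaces the formal embedding of the constant family by a
convergent one. So every fibre of a small representative of the analytic versal deformation of $X$ contains $C$.

\begin{remark}
None of these results extends to $n=3$. There every curve is smoothable and unobstructed \cite{Sc}, so no singular curve
is frozen and there are no generic singularities.
\end{remark}

\begin{thebibliography}{Mu}
\bibitem[Ar]{Ar} M. Artin, \textit{On the solutions of analytic equations}.
Invent. Math. \textbf{5} (1968), 277--291.

\bibitem[Bo]{Bo} S. Bozlee, \textit{Close connectedness of the moduli stack of reduced curves}.
arXiv:2604.03930.

\bibitem[Bu]{Bu} R.-O. Buchweitz, \textit{On Zariski's criterion for equisingularity and non-smoothable
monomial curves}. Part of Th\`ese, Universit\'e Paris VII, 1981.

\bibitem[Er]{Er} D. Erman, \textit{Murphy's law for Hilbert function strata in the Hilbert scheme of points}.
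arXiv:1205.0587.

\bibitem[Gr]{Gr} G.-M. Greuel, \textit{On deformation of curves and a formula of Deligne}.
In: Algebraic geometry (La R\'abida, 1981), Lecture Notes in Math. \textbf{961}, Springer, 1982, 141--168.

\bibitem[Ha]{Ha} R. Hartshorne, \textit{Connectedness of the Hilbert scheme}.
Publ. Math. IH\'ES \textbf{29} (1966), 5--48.

\bibitem[Hi]{Hi} A. Hirschowitz, \textit{La m\'ethode d'Horace pour l'interpolation \`a plusieurs variables}.
Manuscripta Math. \textbf{50} (1985), 337--388.

\bibitem[IE]{IE} A. Iarrobino and J. Emsalem, \textit{Some zero-dimensional generic singularities; finite
algebras having small tangent space}. Compositio Math. \textbf{36} (1978), 145--188.

\bibitem[Je]{Je} J. Jelisiejew, \textit{Pathologies on the Hilbert scheme of points}.
Invent. Math. \textbf{220} (2020), 581--610.

\bibitem[La]{La} L. Lafforgue, \textit{Chirurgie des grassmanniennes}.
CRM Monograph Series \textbf{19}, Amer. Math. Soc., 2003.

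\bibitem[Mu]{Mu} D. Mumford, \textit{Pathologies IV}. Amer. J. Math. \textbf{97} (1975), 847--849.

\bibitem[Pa]{Pa} K. H. Paranjape, \textit{A geometric characterization of arithmetic varieties}.
arXiv:math/0111091.

\bibitem[Pi]{Pi} H. C. Pinkham, \textit{Deformations of algebraic varieties with $\mathbb G_m$ action}.
Ast\'erisque \textbf{20} (1974).

\bibitem[Sc]{Sc} M. Schaps, \textit{Deformations of Cohen--Macaulay schemes of codimension 2 and non-singular
deformations of space curves}. Amer. J. Math. \textbf{99} (1977), 669--685.

\bibitem[St]{St} J. Stevens, \textit{Non-smoothable curve singularities}. arXiv preprint, April 2025.

\bibitem[To]{To} J.-C. Tougeron, \textit{Id\'eaux de fonctions diff\'erentiables}. Springer, 1972.

\bibitem[Va]{Va} R. Vakil, \textit{Murphy's law in algebraic geometry: badly-behaved deformation spaces}.
Invent. Math. \textbf{164} (2006), 569--590.
\end{thebibliography}

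\end{document}
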